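# Cutoff at the entropic time for the $ax+b$ chain modulo every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large prime $p$ and almost every multiplier $a$, we prove that the chain $X_{n+1}=aX_n+b_n$ on $\mathbb F_p$ has total variation cutoff at time $(\log p)/H$, where $H$ is the entropy of a step. The profile is Gaussian unless the step law is uniform on its support, in which case the window is bounded. Cutoff was previously known only under the generalized Riemann hypothesis, and only for most primes. We also find the mixing time of the Chung–Diaconis–Graham process modulo almost every $q$, for every integer multiplier $a\ge2$. This answers a question of Eberhard and Varjú.

## 1. Introduction

Consider the chain
$$X_{n+1}=aX_n+b_n \pmod p,$$
where $a\ne0$ and the $b_n$ are independent with law $\mu$. It was introduced by Chung, Diaconis and Graham [CDG]. Bate and Connor [BC] proved cutoff for a variant with $a=2$ in which the noise between doublings grows with the modulus. We study noise of bounded entropy. The basic question is whether the chain mixes as soon as it has used $\log p$ units of entropy.

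Fix positive weights $\mu_1,\dots,\mu_s$ with sum $1$, where $s\ge2$. Let $\mu$ give these weights to **arbitrary** distinct points of $\mathbb F_p$. Put
$$H=-\sum\mu_i\log\mu_i,\qquad \sigma^2=\sum\mu_i(\log\mu_i)^2-H^2,\qquad H_2=-\log\sum\mu_i^2\le H.$$
Let $d_a(n)$ be the total variation distance of $X_n$ from uniform, and let $\chi_a^2(n)=p\sum_x\mathbb P(X_n=x)^2-1$. Both are nonincreasing in $n$ and do not depend on the starting point. We may therefore take $X_n=\sum_{j<n}b_ja^j$.

### Previous results

The best previous results for typical $a$ are those of Breuillard and Varjú [BV].

* For every prime and all but an $\varepsilon$-fraction of $a$, the mixing time is $O_\varepsilon(\log p\log\log p)$.
* If $\mu$ is the reduction of a fixed measure on $\mathbb Z$, the mixing time is at most $5(\log p)/H_2$ for most $p$ and most $a$.
* For such $\mu$, **assuming the Riemann hypothesis for all Dedekind zeta functions**, there is cutoff at $(\log p)/H$ with window $O(\sqrt{\log p})$ for most $p$ and most $a$. Under the same hypotheses there is $\ell^2$ cutoff at $(\log p)/H_2$ with a bounded window.

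Reaching the entropy bound is described as an open problem in the recent paper [BBK, §1].

### New results

The following theorems are unconditional and hold for every prime. The constant $c>0$ depends only on the weights. Implied constants may also depend on an arbitrary fixed $B\ge1$. We write $\Phi$ for the standard normal distribution function.

**Theorem 1.** Suppose $\sigma>0$. For all but $O(p(\log p)^{-B})$ multipliers $a\in\mathbb F_p^\times$,
$$\sup_{n\ge1}\left|d_a(n)-\Phi\Big(\frac{\log p-nH}{\sigma\sqrt n}\Big)\right|=O\big((\log p)^{-c}\big).$$

**Theorem 2.** For any weights there is a set $\mathcal G\subset\mathbb F_p^\times$, omitting $O(p(\log p)^{-B})$ elements, such that for all $n\ge(\log p)/H_2$,
$$\frac1p\sum_{a\in\mathcal G}\chi_a^2(n)=O\big(pe^{-nH_2}+(\log p)^{-c}\big).$$

Trivially $\chi_a^2(n)\ge pe^{-nH_2}-1$, so Theorem 2 gives $\ell^2$ cutoff with a bounded window. It also covers total variation when $\sigma=0$. In that case $H=H_2=\log s$ and $1-s^n/p\le d_a(n)\le\frac12\chi_a(n)$. So for large $p$ and all but an $\varepsilon$-fraction of $a$, the distance falls from $1-\varepsilon$ to $\varepsilon$ at time $\log_sp+O_\varepsilon(1)$.

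Our last theorem concerns a fixed integer $a\ge2$ and a fixed finitely supported law $\mu$ on $\mathbb Z$ with $\gcd(\operatorname{supp}\mu-\operatorname{supp}\mu)=1$. Let $h=\lim H(X_n)/n>0$ be the entropy rate of the walk on $\mathbb Z$. Eberhard and Varjú [EV, Theorem 1.1] proved that the mixing time modulo $q$ is at least $(1-o(1))(\log q)/h$. They proved the matching upper bound for almost all $q$ when $h>\frac12\log a$, and asked whether this condition can be removed [EV, §8, in particular Open Problem 8.1].

**Theorem 3.** Let $a,\mu$ be as in the last paragraph, with no condition on $h$. Fix $\varepsilon>0$ and let $n=\lceil(1+\varepsilon)(\log Q)/h\rceil$. Then $X_n\bmod q$ is within $\varepsilon$ of uniform in total variation for all but $o(Q)$ of the integers $q\in[Q,2Q)$ coprime to $a$. The same holds for all but $o(Q/\log Q)$ of the primes in this range.

### Method

A nonzero polynomial of degree $n$ has at most $n$ roots. As observed in [BV], this gives an $\ell^2$ bound that is too weak by a factor $n$. They remove this factor by averaging over primes under GRH. We show instead that the weak bound improves itself.

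If the large Fourier coefficients had substantial total mass, adding frequencies would essentially square that mass, at the price of slightly shortening the walk. Repeating this would contradict the root bound. Sections 3 and 4 prove this principle. Section 5 shows that it applies strictly before the entropic time, which is what gives the sharp window.

Root counting, shifting frequencies by powers of $a$, and truncating to typical sequences come from [BV] and [EV]. The trace argument in Lemma 6 is modelled on the bound of Arora, Barak and Steurer [ABS] for small-set expanders. The digit counting in Section 7 goes back to [CDG].

**Notation.** Write $e_q(x)=e^{2\pi ix/q}$. For a measure $\lambda$ on $\mathbb Z/q\mathbb Z$, let $|\lambda|$ be its total mass and let $\hat\lambda(\xi)=\sum_x\lambda(x)e_q(\xi x)$. Indices such as $j<n$ start at $0$. The orthogonal projection onto $V$ is $\Pi_V$. We assume throughout that $p$ is large.

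## 2. Two elementary lemmas

**Lemma 4.** Let $\lambda$ be a subprobability measure on the polynomials of degree less than $n$ over $\mathbb F_p$, with all atoms at most $1/p$. Let $\lambda_a$ be its image under evaluation at $a$. Then
$$\frac1p\sum_{a}\sum_\xi|\hat\lambda_a(\xi)|^2\le n.$$

*Proof.* By Parseval, the left side is $\sum_{P,P'}\lambda(P)\lambda(P')\,\#\{a:P(a)=P'(a)\}$. The diagonal contributes at most $1$, and the other terms at most $n-1$. ∎

**Lemma 5.** Let $\lambda$ be a probability measure on $\mathbb Z/q\mathbb Z$, and let $J$ be a random index. Suppose $g_J*\kappa_J\le\lambda$ for every $J$, where $g_J\ge0$ and $\kappa_J$ is a probability measure. Partition the nonzero frequencies into sets $\mathcal L,\mathcal H$ that do not depend on $J$. Then the total variation distance of $\lambda$ from uniform is at most
$$1-\mathbb E|g_J|+\Big(\mathbb E\sum_{\xi\in\mathcal L}|\hat g_J(\xi)\hat\kappa_J(\xi)|^2\Big)^{1/2}+\Big(\mathbb E\sum_\xi|\hat g_J(\xi)|^2\Big)^{1/2}\max_{\xi\in\mathcal H}\big(\mathbb E|\hat\kappa_J(\xi)|^2\big)^{1/2}.$$

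*Proof.* For a set $A$, write $1_A(x)=\sum c_\xi e_q(\xi x)$. Then $c_0=|A|/q$ and $\sum|c_\xi|^2\le1$. We have
$$c_0-\lambda(A)\le c_0(1-\mathbb E|g_J|)+\mathbb E\sum_{\xi\ne0}|c_\xi\,\hat g_J(\xi)\hat\kappa_J(\xi)|.$$
Apply Cauchy–Schwarz in $(J,\xi)$. On $\mathcal L$, separate $c_\xi$ from $\hat g_J\hat\kappa_J$. On $\mathcal H$, separate $\hat g_J$ from $c_\xi\hat\kappa_J$. ∎

## 3. A sumset lemma

The next lemma says that adding noise of small covariance to a separated set produces almost as many sums as possible.

**Lemma 6.** Fix $A\ge1$ and $\kappa,\gamma\in(0,1)$, and let $N$ be large in terms of these. Let $S$ be a nonempty subset of a finite abelian group, let $\nu$ be a probability measure on the group, and let $w$ map the group into a Hilbert space. Assume:

(a) $|S|,|\operatorname{supp}\nu|\le N^A$ and $\max\nu\le1/|S|$.

(b) $\|w\|\le A$ on $S$ and on $S+\operatorname{supp}\nu$, and $\|w(x)-w(x')\|\ge1/A$ for distinct $x,x'\in S$.

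(c) For $y\sim\nu$, every unit vector $u$ and every $x\in S$,
$$\mathbb E|\langle w(y),u\rangle|^2\le N^{-\kappa},\qquad \mathbb E\|w(x+y)-w(x)-w(y)\|^2\le N^{-\kappa}.$$

Let $x$ be uniform on $S$ and independent of $y\sim\nu$. Then every set $Z$ with $\mathbb P(x+y\in Z)\ge1/3$ has $|Z|\ge N^{-\gamma}|S|^2$.

*Proof.* Put $q=1+\kappa/(4A)$. Choose $r\in(1,q)$ such that
$$\vartheta:=\frac{1-1/r}{1-1/q}\ge1-\frac{\gamma}{2A}.$$
Using counting norms, let $\Lambda$ be the maximum of $\|f*\nu\|_q$ over $f\ge0$ supported in $S$ with $\|f\|_r=1$. We will prove
$$\Lambda\le2\|\nu\|_q.\tag{1}$$
This suffices. Indeed, Hölder's inequality and (a) then give
$$\tfrac13\le|Z|^{1-1/q}\,\big\||S|^{-1}1_S*\nu\big\|_q\le2|Z|^{1-1/q}|S|^{-(1-1/r)}|S|^{-(1-1/q)}.$$
Hence $|Z|\ge6^{-q/(q-1)}|S|^{1+\vartheta}\ge N^{-\gamma}|S|^2$.

*Step 1: the law attached to a maximizer.* Let $f$ attain $\Lambda$, and put $g=f*\nu$. Define a probability law on pairs by
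$$\mathbb P_*(x,y)=\Lambda^{-q}f(x)\nu(y)g(x+y)^{q-1},$$
and write $z=x+y$. By Lagrange multipliers,
$$\sum_y\nu(y)g(x+y)^{q-1}=\Lambda^qf(x)^{r-1}\qquad(x\in\operatorname{supp}f).$$
So under $\mathbb P_*$, the variable $x$ has law $\pi=f^r$. The variable $z$ has law $\pi'=g^q/\Lambda^q$.

The conditional expectation $Q\varphi(z)=\mathbb E_*[\varphi(x)\mid z]$ equals $((f\varphi)*\nu)(z)/g(z)$. By the definition of $\Lambda$,
$$\|Q\varphi\|_{L^q(\pi')}=\Lambda^{-1}\|(f\varphi)*\nu\|_q\le\|f\varphi\|_r=\|\varphi\|_{L^r(\pi)}.\tag{2}$$

We also have $g\le1$, $\Lambda^q\ge\|\nu\|_q^q\ge|\operatorname{supp}\nu|^{1-q}$, and $\sum f\le|S|^{1-1/r}\le|S|^{q-1}$. Thus every function $\psi\ge0$ satisfies
$$\mathbb E_*\psi(x,y)\le N^{\kappa/2}\max_{x\in \operatorname{supp} f}\sum_y\nu(y)\psi(x,y).\tag{3}$$

*Step 2: there are few large eigenvalues.* The operator $K=Q^*Q$ on $L^2(\pi)$ is Markov and positive semidefinite. It is a contraction on $L^1$ and on $L^\infty$. By (2), it is also a contraction from $L^r$ to $L^q$.

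By Riesz–Thorin, $K$ is a contraction from $L^b$ to $L^{b'}$ whenever $(1/b,1/b')$ lies on the broken line through $(0,0)$, $(1/r,1/q)$ and $(1,1)$. Apart from its endpoints, this line lies strictly below the diagonal. So for each $b\in(1,2)$ there is an integer $t=t(b,r,q)$ such that $K^t$ is a contraction from $L^b$ to $L^2$. Consequently
$$\operatorname{tr}K^{2t}=\sum_{\pi(x)>0}\frac{\|K^t1_x\|_{L^2(\pi)}^2}{\pi(x)}\le\sum_x\pi(x)^{2/b-1}\le|S|^{2-2/b}.$$
Fix $b$ with $A(2-2/b)\le\kappa/8$. The number of eigenvalues of $K$ that are at least $1/\log N$ is then at most $(\log N)^{2t}N^{\kappa/8}\le N^{\kappa/4}$.

*Step 3: $z$ almost determines $x$.* Regard $w(x)$ as a vector-valued element of $L^2(\pi)$. Write it as $w_1(x)+w_2(x)$, where $w_1$ is its component along the eigenfunctions just counted. Then $w_1$ takes values in a subspace $V$ of dimension at most $N^{\kappa/4}$. Also $\mathbb E_*\|w_2\|^2\le A^2$ and $\mathbb E_*\|Qw_2\|^2\le A^2/\log N$.

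Put $\mathrm{err}=w(z)-w(x)-w(y)$. By orthogonality,
$$\mathbb E_*\|w_2(x)\|^2=\mathbb E_*\langle w(z),Qw_2(z)\rangle-\mathbb E_*\langle w(y),w_2(x)\rangle-\mathbb E_*\langle\mathrm{err},w_2(x)\rangle.$$
The first term has modulus at most $A^2/\sqrt{\log N}$. Each of the others has modulus at most $AN^{-\kappa/4}$, by Cauchy–Schwarz, (3) and (c). For the second term, (c) is applied for each $x$ with $u$ parallel to $w_2(x)$. Hence $\mathbb E_*\|w_2\|^2=o(1)$.

Summing (c) over an orthonormal basis of $V$ and using (3) gives $\mathbb E_*\|\Pi_Vw(y)\|^2\le N^{-\kappa/4}$. It follows that
$$\Pi_Vw(z)-w(x)=\Pi_Vw(y)+\Pi_V\mathrm{err}-\Pi_{V^\perp}w_2(x)$$
has mean square $o(1)$. Let $\Gamma(z)$ be a point of $S$ whose image under $w$ is nearest to $\Pi_Vw(z)$. By the separation in (b), $\mathbb P_*(x=\Gamma(z))\ge1/2$.

*Step 4.* By Hölder's inequality,
$$\tfrac12\le\Lambda^{-q}\sum_zf(\Gamma(z))\,\nu(z-\Gamma(z))\,g(z)^{q-1}\le\Lambda^{-1}\|f\|_q\|\nu\|_q.$$
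Here we used that the pairs $(\Gamma(z),z-\Gamma(z))$ are distinct. Since $\|f\|_q\le\|f\|_r=1$, this proves (1). ∎

## 4. A polynomial bound on the large spectrum improves itself

Fix $\tau,\beta\in(0,1)$ and $B\ge1$. Let $\alpha\in\mathbb F_p^\times$, let $\rho$ be a symmetric probability measure on $\mathbb F_p$, and put $F=\hat\rho$. Assume:

**(A0)** $F\ge\tau$ everywhere, and every nonzero atom of $\rho$ is at least $\tau$.

Define $\Psi_n(\xi)=-\sum_{j<n}\log F(\alpha^j\xi)$. For a large integer $N$, assume also:

**(A1)** The sums $\sum_{i\in I}\alpha^i$, for $I\subset\{0,\dots,N-1\}$ with $|I|\le N^{1/5}$, are distinct.

**(A2)** $\displaystyle\sum_{\xi:\,\Psi_N(\xi)\le\tau N}e^{-\beta\Psi_N(\xi)}\le N^B$.

**Proposition 7.** There is $c=c(\tau,\beta)>0$ with the following property. Fix $\varepsilon\in(0,1)$, and let $N$ be large in terms of $\tau,\beta,B,\varepsilon$. Under (A0)–(A2), every $n\ge(1+\varepsilon)N$ satisfies
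$$\sum_{\xi\ne0:\ \Psi_n(\xi)\le\tau N}e^{-\Psi_n(\xi)}\le N^{-c}.$$

In this section, asymptotic notation refers to $N\to\infty$. It is uniform in $p,\alpha,\rho$.

### 4.1 Frequencies as vectors

Let $M_n(E)=\#\{\xi:\Psi_n(\xi)\le E\}$. This is nonincreasing in $n$. By (A2),
$$M_n(E)\le N^Be^{\beta E}\qquad(n\ge N,\ E\le\tau N).\tag{4}$$

Let $\mathscr H_n$ be the complex $L^2$ space on $\{0,\dots,n-1\}\times\operatorname{supp}\rho$, with counting measure times $\rho$. Define $v_n(\xi)\in\mathscr H_n$ by
$$v_n(\xi)(j,d)=e_p(d\alpha^j\xi)-1,$$
and put $\Delta(\xi)=2(1-F(\xi))$. Then
$$\|v_n(\xi)\|^2=\sum_{j<n}\Delta(\alpha^j\xi),\qquad \tfrac12\|v_n(\xi)\|^2\le\Psi_n(\xi)\le\tfrac1{2\tau}\|v_n(\xi)\|^2.\tag{5}$$
With pointwise products,
$$v_n(x+y)=v_n(x)+v_n(y)+v_n(x)v_n(y),\qquad \|v_n(x)-v_n(y)\|=\|v_n(x-y)\|.\tag{6}$$
By (A0), $|v_n(y)(j,d)|^2\le\Delta(\alpha^jy)/\tau$. Hence
$$\|v_n(x)v_n(y)\|^2\le\tau^{-1}\Omega_n(x,y),\qquad\text{where }\ \Omega_n(x,y)=\sum_{j<n}\Delta(\alpha^jx)\Delta(\alpha^jy).\tag{7}$$

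We also need an approximate parallelogram inequality:
$$\Psi_n(x+y)+\Psi_n(x-y)\le2\Psi_n(x)+2\Psi_n(y)+2\tau^{-2}\Omega_n(x,y).\tag{8}$$
To prove it, let $d\sim\rho$, and put $\theta=2\pi dx/p$ and $\theta'=2\pi dy/p$. Then
$$F(x+y)F(x-y)=(\mathbb E\cos\theta\cos\theta')^2-(\mathbb E\sin\theta\sin\theta')^2.$$
Since $(1-\cos\theta)(1-\cos\theta')\ge0$, the first expectation is at least $F(x)F(y)-\Delta(x)\Delta(y)/4$. The second square is at most $\Delta(x)\Delta(y)$, by Cauchy–Schwarz. Therefore
$$F(x)^2F(y)^2-F(x+y)F(x-y)\le2\Delta(x)\Delta(y).$$
Divide by $F(x+y)F(x-y)\ge\tau^2$ and use $\log u\le u-1$. Applying the result to $\alpha^jx,\alpha^jy$ and summing over $j$ gives (8).

### 4.2 Shifts escape from small subspaces

In the next two lemmas, $m=\lfloor\varepsilon'N\rfloor$ for a fixed $\varepsilon'\in(0,1)$, and $A\ge1$ is fixed. Put $c_0=\tau/25$.

**Lemma 8.** Let $\zeta\ne0$ satisfy $\|v_{N+m}(\zeta)\|^2\le A\log N$. Let $V\subset\mathscr H_N$ be a subspace of dimension at most $N^{1/6}$. If $N$ is large, some $i<m$ satisfies
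$$\operatorname{dist}(v_N(\alpha^i\zeta),V)^2\ge c_0\log N.$$

*Proof.* Suppose not. Let $k=\lfloor N^{1/5}\rfloor$, and choose $i_1,\dots,i_k<m$ independently and uniformly. Put $X=\sum_l\alpha^{i_l}\zeta$ and $u_l=v_N(\alpha^{i_l}\zeta)$.

For complex numbers $z_l$ of modulus one, induction gives
$$\Big|\prod z_l-1-\sum(z_l-1)\Big|\le\sum_{l<l'}|z_l-1||z_{l'}-1|.$$
For each $j<N$ we have $\mathbb E\Delta(\alpha^{j+i_l}\zeta)\le A(\log N)/m$. So (7) gives
$$\mathbb E\Big\|v_N(X)-\sum_lu_l\Big\|=O(k^2m^{-1/2}\log N)=o(1).$$

Let $\bar u$ be the mean of $\Pi_{V^\perp}\sum u_l$. By independence and our supposition, the mean square deviation from $\bar u$ is at most $kc_0\log N$. Also $k^2/m=o(1)$. Thus, with probability at least $1/2$, the $i_l$ are distinct and
$$\|\Pi_{V^\perp}v_N(X)-\bar u\|\le2\sqrt{kc_0\log N}+1.\tag{9}$$
By (A1), each value of $X$ comes from at most $k!$ tuples with distinct entries. So at least $\frac12(m/k)^k$ values of $X$ satisfy (9).

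The vector $\Pi_Vv_N(X)$ lies in the ball of radius $\sqrt{2N}$ in $V$. This ball can be covered by $\exp(O(N^{1/6}\log N))=e^{o(k)}$ unit balls. Hence there are at least $N^{(4/5-o(1))k}$ values of $X$ whose vectors $v_N(X)$ are pairwise within distance $5\sqrt{kc_0\log N}$.

Subtract one of these values from all of them. By (5) and (6),
$$M_N(\tfrac k2\log N)\ge N^{(4/5-o(1))k}.$$
But (4) bounds the left side by $N^{B+k/2}$, a contradiction. ∎

### 4.3 Squaring the number of frequencies

**Lemma 9.** Fix $\gamma\in(0,1)$. If $N$ is large, $n\ge N+m$ and $0\le E\le A\log N$, then
$$M_n(2E+1)\ge N^{-\gamma}M_{n+m}(E)^2.$$

*Proof.* Let $S=\{\xi:\Psi_{n+m}(\xi)\le E\}$. Let $\nu$ be the law of $y=\alpha^i\xi$, where $i<m$ and $\xi\in S$ are independent and uniform. Then $\nu$ is symmetric. By (4), hypothesis (a) of Lemma 6 holds with a suitable constant in place of $A$.

By (5), $\|v_{n+m}\|^2=O(\log N)$ on $S$. Hence $\|v_n\|^2=O(\log N)$ on $\operatorname{supp}\nu$ and, by (6), on $S+\operatorname{supp}\nu$. Averaging over $i$ gives, for all $j<n$ and $x\in S$,
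$$\mathbb E\Delta(\alpha^jy)=O\Big(\frac{\log N}N\Big),\qquad \mathbb E\,\Omega_n(x,y)=O\Big(\frac{\log^2N}N\Big).\tag{10}$$
By (8) and (10), with probability $1-o(1)$ at least one of $x\pm y$ lies in $Z=\{z:\Psi_n(z)\le2E+1\}$. By symmetry, $\mathbb P(x+y\in Z)\ge1/3$. It remains to find a map $w$ satisfying (b) and (c) of Lemma 6.

Define a positive semidefinite operator on $\mathscr H_n$ by $\Sigma u=\mathbb E[\langle u,v_n(y)\rangle v_n(y)]$. Put $\eta=N^{-1/20}$. Let $V_0$ be the span of the eigenvectors of $\Sigma$ with eigenvalue at least $\eta$, and set
$$w(\xi)=\Pi_{V_0^\perp}v_n(\xi)/\sqrt{\log N}.$$
The upper bound in (b) is clear. Hypothesis (c) holds with $\kappa=1/20$, by the definition of $V_0$ and by (6), (7) and (10).

To prove separation, take distinct $x,x'\in S$ and put $\zeta=x-x'$. By (6), $\|v_{n+m}(\zeta)\|^2=O(\log N)$. Every $u\in V_0$ can be written as
$$u=\mathbb E[\phi(y)v_n(y)],\qquad \mathbb E|\phi(y)|^2\le\|u\|^2/\eta,\tag{11}$$
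by taking $\phi(y)=\langle(\Sigma|_{V_0})^{-1}u,v_n(y)\rangle$.

*Reduction to $\zeta$.* By (10), (11) and Cauchy–Schwarz, unit vectors of $V_0$ have supremum norm $O(N^{-1/3})$. The product $v_n(x')v_n(\zeta)$ has $L^1$ norm $O(\log N)$. Its projection onto $V_0$ therefore has norm $O(N^{-1/3}\log N)$. By (6), the vectors $v_n(x)-v_n(x')$ and $v_n(\zeta)$ have the same norm and differ by this product. By Pythagoras,
$$\operatorname{dist}(v_n(x)-v_n(x'),V_0)^2=\operatorname{dist}(v_n(\zeta),V_0)^2+o(1).\tag{12}$$

*The distance of $v_n(\zeta)$ from $V_0$.* Define $\Sigma'$ on $\mathscr H_N$ in the same way as $\Sigma$, using the random vector $v_N(\alpha^{i'}\xi)$ with $i'<2m$ and $\xi\in S$ independent and uniform. Since $N+2m\le n+m$, its trace is $O(\log N)$. Let $V$ be the span of its eigenvectors with eigenvalue at least $\eta^2$. Then $\dim V=O(N^{1/10}\log N)\le N^{1/6}$.

For $i<m$, let $R_i:\mathscr H_n\to\mathscr H_N$ be restriction to the indices $i,\dots,i+N-1$. It is a contraction, and $R_iv_n(\xi)=v_N(\alpha^i\xi)$. Apply (11) to $u=\Pi_{V_0}v_n(\zeta)$. For every unit vector $u'\perp V$,
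$$|\langle R_iu,u'\rangle|^2\le\frac{\|u\|^2}\eta\,\mathbb E|\langle v_N(\alpha^iy),u'\rangle|^2\le\frac{\|u\|^2}{\eta}\cdot2\langle\Sigma'u',u'\rangle\le2\eta\|u\|^2=o(1).$$
Thus, uniformly in $i<m$,
$$\operatorname{dist}(v_N(\alpha^i\zeta),V)\le\operatorname{dist}(v_n(\zeta),V_0)+o(1).$$
Lemma 8 and (12) now give $\|w(x)-w(x')\|^2\ge c_0-o(1)$. So Lemma 6 applies, and $|Z|\ge N^{-\gamma}|S|^2$. ∎

### 4.4 Proof of Proposition 7

Put $\gamma=(1-\beta)c_0/8$ and $A=(B+1)/(1-\beta)$. Fix an integer $l$ with $B2^{-l}\le\gamma$, and let $m=\lfloor\varepsilon N/(l+1)\rfloor$.

Let $0\le E\le A\log N+1$. Apply Lemma 9 a total of $l$ times, with $2^{l+1}A$ in place of $A$, and then use (4). This gives
$$N^{-\gamma2^l}M_{N+(l+1)m}(E)^{2^l}\le M_{N+m}\big(2^l(E+1)\big)\le N^Be^{\beta2^l(E+1)}.$$
Since $n\ge N+(l+1)m$, we obtain
$$M_n(E)\le N^{2\gamma}e^{\beta(E+1)}.$$

Lemma 8 with $V=0$, together with (5), shows that $\Psi_n(\xi)\ge\frac{c_0}2\log N$ for every $\xi\ne0$. Group the frequencies by the value of $\lceil\Psi_n(\xi)\rceil$. The nonzero frequencies with $\Psi_n\le A\log N$ then contribute
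$$O\big(N^{2\gamma}N^{-(1-\beta)c_0/2}\big)=O(N^{-2\gamma}).$$
By (A2), those with $A\log N<\Psi_n\le\tau N$ contribute at most $N^{B-(1-\beta)A}=N^{-1}$. The proposition follows with $c=\gamma$. ∎

## 5. The hypotheses hold before the entropic time

We return to the chain. Let $L$ be an even constant, chosen below, and put $\alpha=a^L$. Let $U=\sum_{j<L}b_jT^j\in\mathbb F_p[T]$. Let $Y$ be the *type* of this block, meaning the multiset $\{b_0,\dots,b_{L-1}\}$. Define
$$F(\xi)=\mathbb E\,\big|\mathbb E[e_p(\xi U(a))\mid Y]\big|^2.$$
Then $F=\hat\rho$, where $\rho$ is the law of $U(a)-U'(a)$ and $U'$ is a conditionally independent copy of $U$ given $Y$. Define $\Psi_n$ from $F$ and $\alpha$ as in Section 4.

Write $\mu_*=\min\mu_i$. The nonzero atoms of $\rho$ are at least $\mu_*^{2L}$. A constant block is determined by its type, so $F\ge\mu_*^L$. Thus (A0) holds for any $\tau\le\mu_*^{2L}$. By Jensen's inequality,
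$$\prod_{j<L}|\hat\mu(a^j\xi)|^2\le F(\xi).\tag{13}$$

**Lemma 10.** There are an even $L$ and $\beta,\delta,\tau\in(0,1)$, depending only on the weights, such that $\tau\le\mu_*^{2L}$ and, with $N=\lfloor(1-\delta)(\log p)/(LH)\rfloor$,
$$\frac1p\sum_{a\neq0}\ \sum_{\xi:\,\Psi_N(\xi)\le\tau N}e^{-\beta\Psi_N(\xi)}\le4LN.$$

*Proof.* We add auxiliary noise of density $t$. It gains entropy of order $t\log(1/t)$, while changing the exponent in the Fourier transform by only $O(t)$.

Let $d$ be the difference of the two points with weights $\mu_1,\mu_2$. Since $p>s^2$, there is an integer $1\le M\le s^2$ with $Md\notin\operatorname{supp}\mu-\operatorname{supp}\mu$. Let $\omega_i$, for $i<L/2$, be Bernoulli$(t)$ variables independent of each other and of $U$. Put
$$\tilde U=U+Md\sum_{i<L/2}\omega_i(T^{2i}-T^{2i+1}).$$
By the choice of $M$, the polynomial $\tilde U$ determines $U$ and all the $\omega_i$.

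Put $\theta=4s^4t/(\mu_1\mu_2)$, and assume $\theta\le1/2$. Define side information $\tilde Y$ using an independent coin, whose outcome is recorded in $\tilde Y$. With probability $\theta$ it reveals $\tilde U$, and otherwise it reveals only $Y$. There are at most $(L+1)^s$ types, so
$$H(\tilde U\mid\tilde Y)\ge(1-\theta)\Big(LH+\frac L2\,t\log\frac1t-s\log(L+1)\Big).$$
Choose $t$ small, then $L$ large, then $\delta$ small, so that
$$(1-\delta)H(\tilde U\mid\tilde Y)>LH.\tag{14}$$

Next we compare $F$ with $G(\xi)=\mathbb E|\mathbb E[e_p(\xi\tilde U(a))\mid\tilde Y]|^2$. Choose real $\varphi_i$ with $e_p(\xi d(a^{2i}-a^{2i+1}))=\exp(2\sqrt{-1}\,\varphi_i)$. The unordered pairs $\{b_{2i},b_{2i+1}\}$ are independent and determine $Y$. Conditioning on them instead of $Y$ gives
$$F(\xi)\le\prod_i(1-2\mu_1\mu_2\sin^2\varphi_i)\le\exp\Big(-2\mu_1\mu_2\sum_i\sin^2\varphi_i\Big).$$
The squared modulus of the Fourier transform of the auxiliary noise is
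$$\prod_i\big(1-4t(1-t)\sin^2(M\varphi_i)\big)\ge\exp\Big(-8ts^4\sum_i\sin^2\varphi_i\Big)\ge F(\xi)^\theta.$$
By the weighted AM–GM inequality,
$$G\ge\theta+(1-\theta)F^{1+\theta}\ge F^\beta,\qquad\text{where }\ \beta=1-\theta^2.\tag{15}$$

Take $N$ independent copies $(\tilde U_i,\tilde Y_i)$. Put $W=\sum_{i<N}T^{Li}\tilde U_i$ and $\mathbf Y=(\tilde Y_i)_{i<N}$. Let $\mathcal T$ be the event that the conditional probability of the observed $W$, given $\mathbf Y$, is at most $1/p$. The negative logarithm of this probability is a sum of $N$ bounded i.i.d. variables with mean $H(\tilde U\mid\tilde Y)$. By (14) and Hoeffding's inequality, $\mathbb P(\mathcal T^c)\le e^{-c_1N}$, where $c_1>0$ depends only on the weights.

Take $\tau=\min(\mu_*^{2L},c_1/2)$, and suppose $\Psi_N(\xi)\le\tau N$. By (15) and the triangle inequality,
$$\big\|\mathbb E[1_{\mathcal T}\,e_p(\xi W(a))\mid\mathbf Y]\big\|_{L^2}\ge e^{-\beta\Psi_N(\xi)/2}-e^{-c_1N/2}\ge\tfrac12e^{-\beta\Psi_N(\xi)/2}.$$
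Square this and sum over $a$ and these $\xi$. Finally, for each value of $\mathbf Y$, apply Lemma 4 to the conditional law of $W$ restricted to $\mathcal T$. ∎

Fix these constants, so that $N\asymp\log p$. By Markov's inequality, (A2) holds with exponent $B+1$ for all but $O(pN^{-B})$ values of $a$. If (A1) fails, then $a$ is a root of one of $\exp(O(N^{1/5}\log N))$ nonzero polynomials of degree less than $LN$. This excludes only $p^{o(1)}$ values. Let $\mathcal G$ be the set of remaining nonzero $a$.

Put $R=\lceil(1+\delta)N\rceil$, so that
$$LR\le(1-\delta^2/2)(\log p)/H.\tag{16}$$
For $a\in\mathcal G$, let $\mathcal L=\{\xi\ne0:\Psi_R(\xi)\le\tau N\}$, and let $\mathcal H$ be the set of other nonzero frequencies. Proposition 7 and (5) give
$$\sum_{\xi\in\mathcal L}\prod_{i<R}F(\alpha^i\xi)\le N^{-c},\tag{17}$$
$$\sum_{i<R}\big(1-F(\alpha^i\xi)\big)\ge\tau^2N\qquad(\xi\in\mathcal H).\tag{18}$$

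## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Put $I_n=-\sum_{j<n}\log\mu(b_j)$. First suppose $LR\le n\le2(\log p)/H$.

At most $pe^{-N^{1/3}}$ sequences $(b_j)_{j<n}$ have $I_n\le\log p-N^{1/3}$. Using their image in $\mathbb F_p$ as a test set gives
$$d_a(n)\ge\mathbb P(I_n\le\log p-N^{1/3})-e^{-N^{1/3}}.\tag{19}$$

For the upper bound, split the first $LR$ indices into $R$ consecutive blocks of length $L$. Select each block independently with probability $N^{-4/5}$, and let $J$ be the union of the selected blocks. Put $I'=-\sum_{j<n,\,j\notin J}\log\mu(b_j)$. Given $J$, define two measures:

* $g_J$ is the law of $\sum_{j<n,\,j\notin J}b_ja^j$, restricted to the event $I'\ge\log p$.
* $\kappa_J$ is the law of $\sum_{j\in J}b_ja^j$.

Then $g_J*\kappa_J$ is the law of $X_n$ restricted to the same event. We bound the three terms in Lemma 5.

*The lost mass.* The variable $I_n-I'$ is nonnegative and has mean $O(N^{1/5})$. By Markov's inequality,
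$$1-\mathbb E|g_J|\le\mathbb P(I_n\le\log p+N^{1/3})+O(N^{-2/15}).$$

*Frequencies in $\mathcal L$.* For fixed $J$, the event $I'\ge\log p$ is determined by the types of the $R$ blocks and the $b_j$ with $j\ge LR$. Conditioning on these and applying Cauchy–Schwarz gives
$$|\hat g_J(\xi)\hat\kappa_J(\xi)|^2\le\prod_{i<R}F(\alpha^i\xi).$$
By (17), this term is at most $N^{-c/2}$.

*Frequencies in $\mathcal H$.* By (13) and (18),
$$\mathbb E|\hat\kappa_J(\xi)|^2\le\prod_{i<R}\Big(1-N^{-4/5}\big(1-F(\alpha^i\xi)\big)\Big)\le e^{-\tau^2N^{1/5}}.$$
By Lemma 4, the average over $a$ of $\mathbb E\sum_\xi|\hat g_J(\xi)|^2$ is at most $n$. After discarding another $O(pN^{-B})$ values of $a$, this quantity is at most $N^{B+2}$ for all $n$ in our range simultaneously. The last term in Lemma 5 is then $O(1/N)$.

By the Berry–Esseen theorem,
$$\mathbb P(I_n\le\log p\pm N^{1/3})=\Phi\Big(\frac{\log p-nH}{\sigma\sqrt n}\Big)+O(N^{-1/6}).$$
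Together with (19), this proves the theorem for $n$ in our range, after decreasing $c$.

By (16), the Gaussian expression is $1-O(1/N)$ at the left end of the range. It is $O(1/N)$ at the right end. Both it and $d_a(n)$ are nonincreasing in $n$ and lie in $[0,1]$, so the estimate extends to all $n$. ∎

### Proof of Theorem 2

By monotonicity we may assume $(\log p)/H_2\le n\le2(\log p)/H_2$. Then $n\ge LR$, by (16). Put $f_j=|\hat\mu(a^j\xi)|^2$, so that
$$\chi_a^2(n)=\sum_{\xi\ne0}\prod_{j<n}f_j.$$
For $a\in\mathcal G$, the frequencies in $\mathcal L$ contribute at most $N^{-c}$, by (13) and (17).

For the other frequencies, define
$$\Theta_a(\xi)=\sum_{|I|=3}\ \prod_{j\in I}(1-f_j)\prod_{j\notin I}f_j\ \ge0,$$
where $I$ ranges over subsets of $\{0,\dots,n-1\}$. For $\xi\in\mathcal H$, (13) and (18) give $u:=\sum_j(1-f_j)\ge\tau^2N$. Since $0\le f_j\le1$,
$$\Theta_a(\xi)\ge\frac{u(u-1)(u-2)}6\prod_jf_j\gg n^3\prod_jf_j.\tag{20}$$

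Let $D=\sum_{j<n}D_jT^j$, where the $D_j$ are independent and distributed as $b_0-b_1$. The variables $h_j=e^{H_2}1_{\{D_j=0\}}-1$ are independent, bounded and centred. They satisfy $\mathbb E[h_je_p(\xi a^jD_j)]=1-f_j$. Therefore, with $W=\sum_{|I|=3}\prod_{j\in I}h_j$,
$$\Theta_a(\xi)=\mathbb E[We_p(\xi D(a))].$$
We have $|W|=O(n^3)$. The summands of $W$ are orthogonal, so $\mathbb E|W|=O(n^{3/2})$. Separating the case $D=0$ gives
$$\frac1p\sum_{a,\xi}\Theta_a(\xi)=\mathbb E\big[W\cdot\#\{a:D(a)=0\}\big]=O\big(n^3pe^{-nH_2}+n^{5/2}\big).$$
By (20), the frequencies in $\mathcal H$ contribute $O(pe^{-nH_2}+n^{-1/2})$ to the average in the theorem. ∎

## 7. A fixed multiplier: proof of Theorem 3

The case $h>\frac12\log a$ is [EV, Theorem 1.1(ii)]. So assume $h\le\frac12\log a$, which gives $n\ge2(1+\varepsilon)\log_aQ$. Let $\|x\|$ denote the distance from $x$ to the nearest integer. The gcd condition gives $1-|\mathbb Ee^{2\pi ib_0x}|^2\gg\|x\|^2$.

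*Step 1: for most moduli, every nonzero frequency decays.* For $S$ a power of two, put $\ell=\lceil\log_a(4S^2)\rceil$. Call an integer $w\in[S,2S)$ *bad* if some reduced fraction $x$ with denominator $w$ has
$$\sum_{j<\ell}\|a^jx\|^2\le\delta\ell,$$
where $\delta>0$ is a small constant.

For such an $x$, let $x_j\in(-\frac12,\frac12]$ represent $a^jx$ modulo $1$. The integers $k_j=ax_j-x_{j+1}$ satisfy $|k_j|\le a$, and $k_j=0$ when $|x_j|<1/(2a)$. So at most $4a^2\delta\ell$ of $k_0,\dots,k_{\ell-1}$ are nonzero. If $\delta$ is small in terms of $a$, there are $O(S^{1/2})$ such strings.

Each string determines $x_0$. Indeed, $x_0=\sum_{j<\ell}k_ja^{-j-1}+a^{-\ell}x_\ell$, while distinct fractions with denominators below $2S$ differ by more than $1/(4S^2)\ge a^{-\ell}$. Hence $[S,2S)$ contains $O(S^{1/2})$ bad integers.

Fix a large $S_0$. Discard every $q\in[Q,2Q)$ that has a bad divisor $w\ge S_0$. This removes $O(QS_0^{-1/2})$ integers, of which $O(Q^{1/2})$ are prime.

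Let $q$ be a remaining modulus coprime to $a$. Let $\xi\not\equiv0\pmod q$, and let $w$ be the reduced denominator of $\xi/q$. Every $a^j\xi/q$ also has reduced denominator $w$.

* If $w<S_0$, then $\|a^j\xi/q\|\ge1/S_0$ for all $j$.
* Otherwise $w$ is not bad, so any $\ell$ consecutive terms of $\sum_j\|a^j\xi/q\|^2$ sum to at least $\delta\ell$. Here $\ell\le2\log_aQ+O(1)\le n$.

In both cases, for some $c_2>0$ independent of $Q$,
$$\sum_{j<n}\big(1-|\mathbb E\,e_q(b_0a^j\xi)|^2\big)\ge c_2n.\tag{21}$$

*Step 2: applying Lemma 5.* Let $\lambda$ be the law of $X_n$ on $\mathbb Z$. The Shannon–McMillan–Breiman theorem for this walk [EV, Theorem 2.1] says that $-\frac1n\log\lambda(X_n)\to h$ in probability. Thus $\lambda(X_n)\le Q^{-1-\varepsilon/2}$ with probability $1-o(1)$.

Let $\mu_*$ be the smallest nonzero atom of $\mu$. Fix $t>0$ so small that $\mu_*^{-2tn}\le Q^{\varepsilon/2}$ for large $Q$. Let $J$ contain each $j<n$ independently with probability $t$. Given $J$, let $\lambda_J$ be the law of $X'=\sum_{j<n,\,j\notin J}b_ja^j$, and let $\kappa_J$ be the law of $X_n-X'$. Let $g_J$ be the restriction of $\lambda_J$ to its atoms of mass at most $1/Q$.

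We have $\lambda(X_n)\ge\lambda_J(X')\mu_*^{|J|}$, and $|J|\le2tn$ with probability $1-o(1)$. Hence $\mathbb E|g_J|=1-o(1)$.

A nonzero difference of two points in the support of $g_J$ has size $Q^{O(1)}$, so it has $Q^{o(1)}$ divisors. By Parseval,
$$\sum_{Q\le q<2Q}\ \sum_{\xi\bmod q}\Big|\sum_xg_J(x)e_q(\xi x)\Big|^2=\sum_{Q\le q<2Q}q\sum_{x\equiv x'\ (q)}g_J(x)g_J(x')\le2Q\big(1+Q^{o(1)}\big).$$
Average over $J$ and apply Markov's inequality. For some $c_3>0$, all but $O(Q^{1-c_3})$ moduli satisfy $\mathbb E\sum_\xi|\hat g_J(\xi)|^2\le e^{c_2tn/2}$, where the transform is taken modulo $q$.

For the moduli kept in Step 1, (21) gives $\mathbb E|\hat\kappa_J(\xi)|^2\le e^{-c_2tn}$ for all $\xi\ne0$. Lemma 5, with $\mathcal L=\emptyset$, now bounds the distance from uniform by $o(1)+e^{-c_2tn/4}=o(1)$. Since $S_0$ can be arbitrarily large, the theorem follows. ∎

## References

[ABS] S. Arora, B. Barak and D. Steurer, *Subexponential algorithms for Unique Games and related problems*, Proc. 51st IEEE FOCS (2010), 563–572.

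[BC] M. E. Bate and S. B. Connor, *Mixing time and cutoff for a random walk on the ring of integers mod $n$*, arXiv preprint (2014).

[BBK] G. Blachar, E. Breuillard and G. Kozma, *Galois groups of random polynomials of large degree*, arXiv:2609.40123 (2026).

[BV] E. Breuillard and P. P. Varjú, *Cut-off phenomenon for the $ax+b$ Markov chain over a finite field*, Probab. Theory Related Fields 184 (2022), 85–113.

[CDG] F. R. K. Chung, P. Diaconis and R. L. Graham, *Random walks arising in random number generation*, Ann. Probab. 15 (1987), 1148–1165.

[EV] S. Eberhard and P. P. Varjú, *Mixing time of the Chung–Diaconis–Graham random process*, Probab. Theory Related Fields 179 (2021); arXiv:2003.08117.
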